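\documentclass[a4paper,10pt]{amsart}
\title{Derived Equivalences Between Sheaves of Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Mathematics Subject Classification} 2020.
Primary: 14F10; Secondary: 14F08, 16S32, 16D90, 14E05.}
\keywords{Morita theory, tilting complexes, $\mathcal{D}$-modules, cotangent bundles.}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{setup}[equation]{Setup}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\mrm}[1]{\mathrm{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
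\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Az}{\mathcal{A}}
\newcommand{\Der}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ct}{\mathrm{T}^*}
\newcommand{\Tan}{\mathcal{T}}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\k}{\Bbbk}

\begin{document}

\begin{abstract}
Orlov conjectured that a smooth complex variety is determined by its derived
category of coherent $\DD$-modules. Within the class of projective varieties,
we prove this for varieties of general type, and for varieties that are not
uniruled and have a nonzero Chern number. Projective counterexamples show that
neither of the last two conditions can be omitted.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth connected complex variety of dimension $n$. Its sheaf of
differential operators $\DD_X$ is an associative deformation, in the filtered
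sense, of the algebra of functions on the cotangent bundle $\Ct X$. We write
$\Db(\DD_X)$ for the bounded derived category of coherent left $\DD_X$-modules.
If $Y$ is a second smooth variety, and $\Db(\DD_X)$ and $\Db(\DD_Y)$ are
equivalent as $\C$-linear triangulated categories, then $\DD_X$ and $\DD_Y$ are
called {\em derived Morita equivalent}.

In the affine case derived Morita theory reduces to the classical theory.
Yekutieli \cite{Ye} proved this for formal deformations of commutative rings.
For differential operators it follows from work of Yekutieli and Zhang
\cite{YZ}, and Tikaradze \cite{Ti} showed that the cotangent bundles are then
isomorphic. Projective varieties behave differently. The Radon transform, for
one, is a derived equivalence that does not preserve modules.

Orlov has nevertheless conjectured that derived Morita equivalence of $\DD_X$
and $\DD_Y$ implies $X \cong Y$; see the introduction of \cite{Ti}. As far as we
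know, the only projective case that has been treated in arbitrary dimension is
that of abelian varieties, which is credited to Arinkin and Favero.

Suppose that $X$ and $Y$ are projective, and that $\DD_X$ and $\DD_Y$ are
derived Morita equivalent. Our main result (Theorem \ref{thm:main}) is that
$X \cong Y$ in each of these cases:
\begin{itemize}
\item $X$ is of general type.
\item $X$ is not uniruled, and some Chern number of $X$ is nonzero.
\item $X$ has Picard number one, its top Segre number $s_n(X)$ is nonzero, and
its tangent bundle is not big.
\end{itemize}
This covers K3 surfaces, hyperk\"ahler varieties, Calabi--Yau varieties with
nonzero Euler number, and hypersurfaces of degree and dimension at least $3$.
For coherent $\OO$-modules the corresponding theorem of Bondal and Orlov
\cite{BO} needs $\pm K_X$ to be ample, and it fails both for K3 surfaces and for
threefolds of general type. If we only assume $s_n(X) \neq 0$, then $X$ and $Y$
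are still stably birational and have the same Hodge numbers (Corollary
\ref{cor:stable}).

Some hypotheses are needed, because the conjecture is false for projective
varieties in general. It fails for rational threefolds (Proposition
\ref{prop:radon}). It also fails for fourfolds with nef canonical class, where
$X$ and $Y$ can even have different fundamental groups (Theorem
\ref{thm:pi1}).

The proof goes through characteristic $p$. There a two-sided tilting complex has
a support in $\Ct Y \times \Ct X$, which is proper over both factors. The main
step is to show that this support is generically the graph of a map. If it were
not, $\Ct X$ would be fibred by complete subvarieties, and in Section
\ref{sec:geom} we rule this out by moving the fibres with dilations and
translations of $\Ct X$. A degree estimate then carries the graph back to $\C$.

\section{Reduction of Tilting Complexes Modulo $p$}

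In this section we set up two-sided tilting complexes for sheaves of
differential operators, and check that they can be reduced modulo $p$. All
varieties in the paper are irreducible.

The base ring $\Lambda$ is either a field, or a subring of $\C$ that is smooth
over $\Z$. For a smooth projective $\Lambda$-scheme $X$, the sheaf $\DD_X$ is
the enveloping algebra of the tangent Lie algebroid $\Tan_{X/\Lambda}$; there
are no divided powers. Let $\Der(\DD_X)$ be the unbounded derived category of
quasi-coherent left $\DD_X$-modules. Its compact objects are the complexes with
bounded coherent cohomology. They form the category $\Db(\DD_X)$, which is the
thick subcategory generated by the modules $\DD_X \otimes_{\OO_X} L$, for line
bundles $L$.

A complex $T \in \Der(\DD_Y \boxtimes \DD_X^{\op})$ on $Y \times X$ defines a
functor
\[ \Phi_T : \Der(\DD_X) \to \Der(\DD_Y), \qquad
\Phi_T(M) := \mrm{R}\pr_{Y*} (T \otimes^{\mrm{L}}_{\DD_X} M) . \]
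Composition of functors corresponds to convolution $S \circ T$ of complexes.
The unit for convolution is the diagonal bimodule $\DD_X$.

\begin{dfn}
A complex $T \in \Db(\DD_Y \boxtimes \DD_X^{\op})$ is a {\em two-sided tilting
complex} if $S \circ T \cong \DD_X$ and $T \circ S \cong \DD_Y$ for some
$S \in \Db(\DD_X \boxtimes \DD_Y^{\op})$.
\end{dfn}

The analogue of Rickard's theorem is a combination of known results.

\begin{thm} \label{thm:kernel}
Let $X$ and $Y$ be smooth projective complex varieties. Then $\DD_X$ and $\DD_Y$
are derived Morita equivalent if and only if there is a two-sided tilting
complex in $\Db(\DD_Y \boxtimes \DD_X^{\op})$.
\end{thm}

\begin{proof}
A two-sided tilting complex gives an equivalence of the unbounded categories,
and this preserves compact objects.

For the converse, recall that the bounded derived category of an abelian
category has a unique DG enhancement \cite{CNS}. So there is an equivalence of
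the enhancements, and it extends to a DG equivalence
$\Phi : \Der(\DD_X) \to \Der(\DD_Y)$. Continuous DG functors between these
categories correspond to objects of $\Der(\DD_Y \boxtimes \DD_X^{\op})$; see
\cite{To} and \cite[Section 5]{DG}. The object $T$ corresponding to $\Phi$ is
the image of the diagonal bimodule under the equivalence
$\Phi \otimes \mrm{id}$, so it is compact. The same holds for $\Phi^{-1}$.
\end{proof}

\begin{lem} \label{lem:coh}
Let $T$ be a two-sided tilting complex over $\C$. The sheaves $\mrm{H}^i T$ are
coherent over $\DD_Y \boxtimes \OO_X$ and over $\OO_Y \boxtimes \DD_X^{\op}$.
\end{lem}

\begin{proof}
The structure sheaf of the diagonal of $X \times X$ lies in the thick
subcategory generated by the line bundles $L \boxtimes L'$. Hence $T$, viewed
in $\Der(\DD_Y \boxtimes \OO_X)$, lies in the thick subcategory generated by
the objects $\Phi_T(\DD_X \otimes L) \boxtimes L'$. These have coherent
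cohomology, because $\Phi_T$ preserves compact objects. For the second
assertion use right modules.
\end{proof}

We shall often use {\em generic freeness} in the following form. Suppose a
$\Lambda$-algebra has a nonnegative exhaustive filtration whose associated
graded algebra is commutative and finitely generated. Then any finitely
generated module over it becomes free over $\Lambda$ once a suitable nonzero
element of $\Lambda$ is inverted. To see this, apply Grothendieck's lemma to the
graded module of a good filtration.

\begin{prop} \label{prop:spread}
Let $T \in \Db(\DD_Y \boxtimes \DD_X^{\op})$ be a two-sided tilting complex over
$\C$. There are a subring $\Lambda \subset \C$, smooth over $\Z$, and models
$X_\Lambda, Y_\Lambda, T_\Lambda$, such that the following hold for every
homomorphism from $\Lambda$ to a field $\k$.
\begin{enumerate}
\item $T_\k := \k \otimes^{\mrm{L}}_\Lambda T_\Lambda$ is a two-sided tilting
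complex.
\item $\mrm{H}^i T_\k \cong \k \otimes_\Lambda \mrm{H}^i T_\Lambda$.
\item The sheaves $\mrm{H}^i T_\Lambda$ and $\mrm{H}^i T_\k$ have the coherence
properties of Lemma \textup{\ref{lem:coh}}.
\end{enumerate}
\end{prop}

\begin{proof}
The field $\C$ is the filtered union of its subrings that are smooth over $\Z$.
Compact objects, and isomorphisms between them, descend to one of these. So
there are models $T_\Lambda$ and $S_\Lambda$ of $T$ and of its inverse $S$. By
generic freeness we can make their cohomology sheaves flat over $\Lambda$. This
gives (2), and shows that $\mrm{H}^i T_\Lambda \subset \mrm{H}^i T$.

Cover $Y \times X$ by finitely many products $Y' \times X'$ of affine open
sets. On each of them choose finitely many generators of $\mrm{H}^i T$ over
$\DD(Y') \otimes \OO(X')$, including bimodule generators of
$\mrm{H}^i T_\Lambda$. Choose also finitely many vector fields generating
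$\Tan(X'_\Lambda)$, and express their action on the chosen generators as
combinations of these generators. After enlarging $\Lambda$, all of this is
defined over $\Lambda$. The span of the generators over
$\DD(Y'_\Lambda) \otimes \OO(X'_\Lambda)$ is then a sub-bimodule, so it is
everything. The other side, and the complex $S$, are treated alike. This
proves (3).

Since $Y_\Lambda$ is proper, it now follows that $\Phi_{S_\Lambda}$ sends each
module $\DD_{Y_\Lambda} \otimes L$ to a complex with bounded coherent
cohomology. Therefore $S_\Lambda \circ T_\Lambda$ is compact. Likewise
$T_\Lambda \circ S_\Lambda$ is compact. So the isomorphisms
$S \circ T \cong \DD_X$ and $T \circ S \cong \DD_Y$ descend to a larger
$\Lambda$. Finally, convolution commutes with derived base change, as it does
for rings \cite[Section 1]{Ye}. This gives (1).
\end{proof}

\section{Complete Subvarieties of Cotangent Bundles} \label{sec:geom}

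This section is purely geometric. It takes place in the following situation.

\begin{setup} \label{setup:p}
$\k$ is an algebraic closure of a finite field, $X$ is a smooth projective
variety of dimension $n$ over $\k$, $H$ is an ample divisor on $X$, and
$U := \Ct X$.
\end{setup}

For a vector bundle $E$ we denote by $\PP(E)$ the bundle of lines in $E$. The
{\em top Segre number} $s_n(X)$ is the degree of the zero-dimensional part of
$c(\Tan_X)^{-1}$. Up to sign it equals the top self-intersection of $\OO(1)$ on
$\PP(\Omega_X)$.

A closed subset of a product of two varieties is called {\em biproper} if it is
proper over both factors. Transposes and compositions of biproper
correspondences are biproper. Note also that a complete subvariety of $U$ is
finite over $X$, since $U \to X$ is affine.

\begin{lem}[Translation trick] \label{lem:trans}
Let $U^0 \subset U$ be open, let $\pi : U^0 \to B$ be a proper morphism to an
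affine variety, and let $G$ be a fibre of $\pi$. Let $\gamma : C \to G$ be a
morphism from a smooth projective curve, and let $E$ be the pullback of
$\Omega_X$ to $C$.
\begin{enumerate}
\item For all $\tau$ in an open neighbourhood of $0$ in $\mrm{H}^0(C, E)$, the
image of $\gamma + \tau : C \to U$ lies in a fibre of $\pi$.
\item $E$ has no subsheaf of positive degree.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $C$ is complete, the condition $(\gamma + \tau)(C) \subset U^0$ is
open in $\tau$. A morphism from $C$ to $B$ is constant.

(2) Suppose there is such a subsheaf. Pulling back by Frobenius multiplies its
degree by the characteristic, and does not change the genus. By Riemann--Roch we
may therefore assume that $\dim \mrm{H}^0(C, E) > n$. Then some section
$\tau \neq 0$ vanishes at a point $c \in C$. For all but finitely many
$t \in \k$ the curve $\gamma + t \tau$ lies in a fibre of $\pi$. This fibre
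contains $\gamma(c)$, so it is $G$. But then $G$ is not finite over $X$.
\end{proof}

We need two known results. The first is Campana's quotient theorem, in the form
proved by Koll\'ar in all characteristics \cite[Theorem IV.4.16]{Ko}.

\begin{thm}[Campana, Koll\'ar] \label{thm:quot}
Let $\bar{U}$ be a normal projective variety. Let $\mathcal{C} \to N$ and
$\mathcal{C} \to \bar{U}$ be morphisms of projective schemes, the first with
connected fibres. Call two points of $\bar{U}$ equivalent if they are equal, or
are joined by a connected chain of images of fibres of $\mathcal{C} \to N$. Then
there are a dense open set $U^0 \subset \bar{U}$ and a proper morphism
$U^0 \to B$ whose fibres are equivalence classes. Two points in the same fibre
are joined by a chain of bounded length.
\end{thm}

The second is due to Lange and Stuhler \cite{LS}. Let $E$ be a vector bundle of
degree $0$ on a smooth projective curve over our field $\k$. If all Frobenius
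pullbacks of $E$ are semistable, then $E$ becomes trivial on a finite cover of
the curve.

\begin{thm} \label{thm:geom}
In Setup \textup{\ref{setup:p}}, assume one of the following:
\begin{enumerate}
\item[(i)] $K_X$ is big.
\item[(ii)] $K_X$ is pseudo-effective, and some Chern number of $X$ is nonzero.
\item[(iii)] $s_n(X) \neq 0$.
\end{enumerate}
Let $V$ be a quasi-projective variety, and let $Z \subset V \times U$ be a
biproper closed subset whose fibres $Z^v \subset U$, for $v \in V$, are
connected. Then there is a dense open set $U^0 \subset U$ such that every $Z^v$
meeting $U^0$ is a single point.
\end{thm}

\begin{proof}
{\em Step 1: the fibration.}
Choose projective compactifications $\bar{U}$ and $\bar{V}$, with $\bar{U}$
normal, and let $\bar{Z}$ be the closure of $Z$. Because $Z$ is biproper, a
fibre of $\bar{Z} \to \bar{V}$ is either one of the sets $Z^v$ or is disjoint
from $U$. Apply Theorem \ref{thm:quot} to the Stein factorization of
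$\bar{Z} \to \bar{V}$. The set $U$ is a union of equivalence classes. So after
shrinking $B$ we have a dense open set $U^0 \subset U$, and a proper morphism
$\pi : U^0 \to B$ with connected fibres, such that every $Z^v$ meeting $U^0$
lies in a fibre.

Taking a Stein factorization and shrinking again, we may assume that $B$ is
affine and that $\pi$ is flat with irreducible fibres. Let $e$ be their
dimension. We must prove that $e = 0$, so let us suppose that $e > 0$.

Let $R$ be the closure of $U^0 \times_B U^0$ in $U \times U$, with its reduced
structure. It is irreducible of dimension $2n + e$. It is biproper, since by the
bound on the length of chains it lies in a finite union of compositions of $Z$
and its transpose. The fibre of $R$ over a point $u \in U^0$ is the fibre of
$\pi$ through $u$.

\smallskip
{\em Step 2: condition \textup{(i)} fails.}
A general point of $X$ lies on the image $C$ of a curve contained in a fibre of
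$\pi$. By Lemma \ref{lem:trans}(2) we have $K_X \cdot C \leq 0$. So $K_X$ is not
big.

\smallskip
{\em Step 3: condition \textup{(iii)} fails.}
Let $\mathbb{G}_{\mrm{m}}$ act on $U$ by dilations. If $G$ is a fibre of $\pi$,
then $tG \subset U^0$ for general $t$, and so $tG$ lies in a fibre. Hence $R$ is
stable under the diagonal action. If $(u, u') \in R$ and $u$ is a zero covector,
then $(u, t u') \in R$ for all $t$, and properness forces $u'$ to be a zero
covector. The same is true with $u$ and $u'$ exchanged.

Thus the projectivization
\[ \PP(R) \subset \PP(\pr_1^* \Omega_X \oplus \pr_2^* \Omega_X) \]
is a projective variety of dimension $2n - 1 + e$, with two surjective morphisms
$r_1, r_2 : \PP(R) \to \PP(\Omega_X)$. Writing $\xi := c_1(\OO(1))$ on
$\PP(\Omega_X)$, we have
\begin{equation} \label{eqn:xi}
r_1^* \xi = r_2^* \xi ,
\end{equation}
because both sides are the class of $\OO(1)$ on $\PP(R)$. Therefore
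\[ (r_1^* \xi)^{2n-1} \cdot (r_2^* H)^e = r_2^*(\xi^{2n-1} \cdot H^e) = 0 . \]
The class $r_2^* H$ is ample on a general fibre of $r_1$, so the left hand side
is a nonzero multiple of $s_n(X)$. We conclude that $s_n(X) = 0$.

\smallskip
{\em Step 4: the image of $R$ in $X \times X$.}
From here on we assume that $K_X$ is pseudo-effective. Let $G$ be a fibre of
$\pi$. The images of the fibres form a family covering $X$, so
$K_X \cdot H^{e-1} \cdot G \geq 0$. On the other hand $-K_X$ is nef on $G$, by
Lemma \ref{lem:trans}(2). Hence $K_X$ is numerically trivial on $G$.

Take $u, u' \in G$, and a smooth projective curve $\gamma : C \to G$ with
$\gamma(c) = u$ and $\gamma(c') = u'$. The pullback $E$ of $\Omega_X$ has degree
$0$. By Lemma \ref{lem:trans}(2), all its Frobenius pullbacks are semistable.
Replacing $C$ by a finite cover, we may assume that $E$ is trivial. Lemma
\ref{lem:trans}(1) shows that
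\[ (u + \tau(c), \, u' + \tau(c')) \in U^0 \times_B U^0 \]
for general $\tau \in \mrm{H}^0(C, E) \cong \k^n$. So every nonempty fibre of
$U^0 \times_B U^0 \to X \times X$ has dimension at least $n$.

Let $W \subset X \times X$ be the closure of the image of $R$, let
$p_1, p_2 : W \to X$ be the projections, and put $E_j := p_j^* \Omega_X$. We
have just seen that $\dim W \leq n + e$. The morphism from $R$ to the total
space of $E_j$ is proper and affine, hence finite. It follows that
$\dim W = n + e$, and that this morphism is surjective.

\smallskip
{\em Step 5: condition \textup{(ii)} fails.}
By Step 4 the morphisms $\PP(R) \to \PP(E_j)$ are finite and surjective, of
some degrees $d_j$. Pushing the powers of the class (\ref{eqn:xi}) forward to
$W$, we obtain these identities of Segre classes in the Chow group of $W$:
\[ d_1 \, s_i(E_1) \cap [W] = d_2 \, s_i(E_2) \cap [W] \quad
\text{for all } i . \]
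The case $i = 0$ says that $d_1 = d_2$. Segre classes are commuting operators,
so we may replace $E_1$ by $E_2$ in a monomial one factor at a time. Hence
$c(E_1) \cap [W] = c(E_2) \cap [W]$ modulo torsion, for every polynomial $c$ in
the Chern classes. When $c$ is homogeneous of degree $n$ this gives
\[ p_1^* c(\Omega_X) \cdot (p_2^* H)^e = p_2^* \bigl( c(\Omega_X) \cdot H^e
\bigr) = 0 . \]
A general fibre of $p_1$ has dimension $e$, and $p_2^* H$ is ample on it. So the
left hand side is a positive multiple of the Chern number $c(\Omega_X)$. Thus
all Chern numbers of $X$ vanish.
\end{proof}

\section{From Tilting Complexes to Birational Maps}

Throughout this section we assume:

\begin{setup} \label{setup:0}
$X$ and $Y$ are smooth projective complex varieties, $n := \dim X$, and $\DD_X$
and $\DD_Y$ are derived Morita equivalent. One of these conditions holds:
\begin{enumerate}
\item[(i)] $X$ is of general type.
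\item[(ii)] $X$ is not uniruled, and some Chern number of $X$ is nonzero.
\item[(iii)] $s_n(X) \neq 0$.
\end{enumerate}
\end{setup}

Choose $T$ as in Theorem \ref{thm:kernel}, and $\Lambda$ as in Proposition
\ref{prop:spread}. We consider homomorphisms $\Lambda \to \k$, where $\k$ is an
algebraic closure of some $\mathbb{F}_p$. We allow ourselves to invert finitely
many nonzero elements of $\Lambda$.

The variety $X_\k$ satisfies the corresponding condition of Theorem
\ref{thm:geom}. Indeed, in case (ii) the class $K_X$ is pseudo-effective by
\cite{BDPP}. Bigness and pseudo-effectivity pass to $X_\k$ by semicontinuity,
and Chern numbers do not change.

Put $U := \Ct X_\k$ and $V := \Ct Y_\k$, and denote principal symbols by
$\sigma$. We recall the structure of $\DD_{X_\k}$ from \cite[Section 2]{BMR}.
Its centre is generated by the elements $f^p$ and $\theta^p - \theta^{[p]}$, for
functions $f$ and vector fields $\theta$. We identify the centre with the ring
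of $p$-th powers $\OO_U^{\,p}$, sending these elements to $f^p$ and
$\sigma(\theta)^p$. Then $\DD_{X_\k}$ localizes to an Azumaya algebra $\Az_X$ of
degree $p^n$ over $\OO_U^{\,p}$. Its generic fibre $Q_X$ is a division ring with
centre $\k(U)^p$. For each closed point $u \in U$ there is one simple module
$\delta_u$ supported at $u$. It has dimension $p^n$, and
$\opn{Ext}^*(\delta_u, \delta_u)$ is an exterior algebra on $2n$ generators.

So $T_\k$ is a complex of $\Az_Y$-$\Az_X$-bimodules. Let $Z \subset V \times U$
be its support. By Proposition \ref{prop:spread}(3), $Z$ is finite over
$V \times X_\k$ and over $Y_\k \times U$. In particular $Z$ is biproper.

\begin{lem} \label{lem:graph}
We have $\dim Y = n$. Exactly one irreducible component $\Gamma_\k$ of $Z$
dominates $U$ or $V$, and it is the closure of the graph of a birational map
$\phi_\k : V \dashrightarrow U$. The stalk of $\bigoplus_i \mrm{H}^i T_\k$ at the
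generic point of $\Gamma_\k$ has dimension one over $Q_X$ and over $Q_Y$.
\end{lem}

\begin{proof}
Write $\Phi := \Phi_{T_\k}$. By the Nakayama Lemma, a closed point $(v, u)$ lies
in $Z$ if and only if $\opn{RHom}(\Phi(\delta_u), \delta_v) \neq 0$. Hence the
two fibres of $Z$ are
\[ Z_u = \opn{Supp} \Phi(\delta_u), \qquad
Z^v = \opn{Supp} \Phi^{-1}(\delta_v) . \]
They are nonempty and connected, because these complexes have endomorphism ring
$\k$. Let $U^0$ be the open set provided by Theorem \ref{thm:geom}.

Take $u \in U^0$ and $v \in Z_u$. The complex $\Phi^{-1}(\delta_v)$ is supported
at $u$ alone. Between two nonzero finite length modules supported at $u$ there
is always a nonzero homomorphism factoring through $\delta_u$. Since
$\Phi^{-1}(\delta_v)$ has no negative self-extensions, it has only one
cohomology module; and since its endomorphism ring is $\k$, that module is
$\delta_u$. So $\Phi(\delta_u)$ is a shift of $\delta_v$, and $Z_u = \{v\}$.
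Comparing Ext algebras gives $\dim Y = n$.

The part of $Z$ over $U^0$ thus maps bijectively to $U^0$ and injectively to
$V$. So just one component $\Gamma_\k$ dominates $U$. It has dimension $2n$ and
dominates $V$. For general $v$ the fibre $Z^v$ is a single point, so no other
component dominates $V$.

Let $M$ be the stalk in the statement. For general $u$ and $v$, generic
flatness shows that the total cohomologies of
\[ \Phi(\delta_u) = T_\k \otimes^{\mrm{L}}_{\Az_X} \delta_u
\quad \text{and} \quad
\Phi^{-1}(\delta_v) = \opn{RHom}_{\Az_Y}(T_\k, \delta_v) \]
have dimensions $p^n \dim_{Q_X} M$ and $p^n \dim_{Q_Y} M$. Both dimensions equal
$p^n$, so $M$ has dimension one on each side.

A nonzero element $m \in M$ defines an isomorphism $\iota : Q_X \to Q_Y$ by the
rule $m a = \iota(a) m$. Restricting $\iota$ to the centres and extracting
$p$-th roots, we get an isomorphism of $\k$-algebras
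$\phi_\k^* : \k(U) \to \k(V)$. The graph of $\phi_\k$ is dense in $\Gamma_\k$.
\end{proof}

Let $\bar{U}$ and $\bar{V}$ be the projective bundles
$\PP(\Omega \oplus \OO)$ over $X_\k$ and $Y_\k$. Fix projectively normal
embeddings of them, defined over $\Lambda$.

\begin{lem} \label{lem:bound}
After localizing $\Lambda$, the degree of the closure of $\Gamma_\k$ in
$\bar{V} \times \bar{U}$ is bounded independently of the homomorphism
$\Lambda \to \k$.
\end{lem}

\begin{proof}
Choose affine open sets $X' \subset X_\Lambda$ and $Y' \subset Y_\Lambda$ that
meet all fibres, with \'etale coordinates on $X'$. Let $a_1, \ldots, a_s \in
\DD(X')$ consist of generators of $\OO(X')$ and of the coordinate vector fields.
Their symbols generate $\OO(\Ct X')$, and in $Q_X$ we have
$a_j^p = \sigma(a_j)^p$. Put
\[ B := \DD(Y'), \qquad
P := \bigoplus\nolimits_i \, (\mrm{H}^i T_\Lambda)(Y' \times X') . \]
Then $P$ is finitely generated over a polynomial ring $B[t_1, \ldots, t_l]$,
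where the $t_i$ act through $\OO(X')$. By Lemma \ref{lem:graph} the space
$Q_Y \otimes_{B_\k} P_\k = M$ has dimension one over $Q_Y$.

We claim that a finite $B$-linearly independent subset of $P$ stays independent
in every $P_\k$, after $\Lambda$ is localized. Let $N$ be its span. Choose a
finitely generated $B$-submodule $F_0 \supset N$ that generates $P$ over
$B[t_1, \ldots, t_l]$, and put $F_{i+1} := F_i + \sum_j t_j F_i$. Apply generic
freeness to the $B$-module $F_0 / N$ and to the $B[t_1, \ldots, t_l]$-module
$\bigoplus_{i \geq 0} F_{i+1} / F_i$. This makes $P / N$ flat over $\Lambda$,
and the claim follows.

Consequently any two elements of $P$ are linearly dependent over $B$. On the
other hand $P$ is not a torsion $B$-module. For if it were, then each of its
finitely many generators would be killed by a nonzero element of $B$, and $P_\k$
would be torsion for general $\Lambda \to \k$. Choose $m \in P$ that is not
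torsion. There are relations
\[ b_j \, m \, a_j = b'_j \, m, \qquad b_j, b'_j \in B, \quad b_j \neq 0 . \]
After localizing $\Lambda$, the elements $b_j$ are nonzero in every $B_\k$, and
$m$ is nonzero in every $M$. For the isomorphism $\iota$ defined by $m$ we then
have $\iota(a_j) = b_j^{-1} b'_j$.

Let $q := p^{2n}$, and let $\Nm : Q_Y \to \k(V)^p$ be the determinant of left
multiplication over the centre. If $b \in Q_Y$ and $h \in \k(V)$ satisfy
$b^p = h^p$, then $\Nm(b) = h^q$. In particular $\Nm(g) = g^q$ for
$g \in \k(Y_\k)$, and the functions $h_j := \phi_\k^* \sigma(a_j)$ satisfy
\begin{equation} \label{eqn:norm}
h_j^{\,q} = \Nm(b'_j) / \Nm(b_j) .
\end{equation}

In \'etale coordinates $y$, the sheaf $\DD_{Y_\k}$ has a basis $y^I \partial^J$
over its centre, with all exponents less than $p$, and this basis is compatible
with the order filtration. So the norm of a regular operator of order $\leq r$
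is a regular function, of degree $\leq qr$ along the fibres of $V \to Y_\k$.
The orders of $b_j$ and $b'_j$, and their poles on $Y$, are bounded
independently of $\k$. Hence there is an effective divisor $D$ on $\bar{V}$,
defined over $\Lambda$, such that $\Nm(b_j)$ and $\Nm(b'_j)$ are sections of
$\OO(qD)$. By (\ref{eqn:norm}), the polar divisor of $h_j$ has degree at most
$\deg D$.

The affine coordinates of $\bar{U}$ are fixed rational expressions in the
$\sigma(a_j)$. Therefore $\phi_\k$ is defined by a linear system of divisors of
bounded degree on $\bar{V}$, and so by homogeneous forms of bounded degree.
B\'ezout's theorem now bounds the degree of its graph.
\end{proof}

\begin{thm} \label{thm:bir}
In Setup \textup{\ref{setup:0}} there is a birational map
$\phi : \Ct Y \dashrightarrow \Ct X$, defined over $\C$, such that the closure
$\Gamma \subset \Ct Y \times \Ct X$ of its graph is biproper.
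\end{thm}

\begin{proof}
Integral subvarieties of bounded degree in the geometric fibres of a projective
$\Lambda$-scheme form a bounded family \cite{Gr}. So by Lemma \ref{lem:bound}
the closures of the $\Gamma_\k$ are members of one family of subvarieties of
$\bar{V} \times \bar{U}$, parameterized by a $\Lambda$-scheme of finite type.
Consider these conditions on a member: it is geometrically integral; it maps
birationally to $\bar{V}$ and to $\bar{U}$; and it meets neither
$(\bar{V} \setminus V) \times U$ nor $V \times (\bar{U} \setminus U)$. They
define a constructible subset of the parameter scheme. The image of this subset
in $\opn{Spec} \Lambda$ is constructible and contains all closed points. Hence
it contains the generic point, and there is a member over $\C$ satisfying the
conditions.
\end{proof}

\begin{rem}
The use of the centre modulo $p$ to study isomorphisms of rings of differential
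operators goes back to Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich
\cite{BK}. Theorem \ref{thm:bir} is a projective counterpart of the theorem of
\cite{Ti}. Degrees of supports modulo $p$ were bounded by Bitoun \cite{Bi} for
holonomic modules, but we do not know in advance that $T$ is holonomic. The idea
of finding a birational map inside the support of a kernel is Kawamata's
\cite{Ka}. His argument relies on positivity of the canonical bundle, which is
trivial on $\Ct X$; Theorem \ref{thm:geom} takes its place.
\end{rem}

\section{Reconstruction of the Variety}

In this section the base field is $\C$. For the two lemmas, $X$ and $Y$ are
smooth projective varieties, and $\phi : \Ct Y \dashrightarrow \Ct X$ is a
birational map whose graph has biproper closure $\Gamma$. We fix a resolution
$\tilde{\Gamma} \to \Gamma$, and write $a : \tilde{\Gamma} \to \Ct X$ and
$b : \tilde{\Gamma} \to \Ct Y$ for the resulting proper birational morphisms.

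\begin{lem} \label{lem:crep}
The relative canonical divisors of $a$ and $b$ are equal. In particular $\phi$
is an isomorphism in codimension one.
\end{lem}

\begin{proof}
Let $\omega_X$ and $\omega_Y$ be the Liouville volume forms, and write
$a^* \omega_X = h \cdot b^* \omega_Y$. Since $b$ is an isomorphism over the
complement of a set of codimension two, $h$ is a regular function on $\Ct Y$.
Likewise $h^{-1}$ is regular on $\Ct X$. So $h$ is a unit on $\tilde{\Gamma}$,
and the two forms have the same divisor. The support of this divisor is the
union of the exceptional divisors of $a$, and also of those of $b$.
\end{proof}

\begin{lem} \label{lem:iso}
If $X$ is not uniruled, then $X \cong Y$.
\end{lem}

\begin{proof}
The dominant rational map $\Ct Y \dashrightarrow X$ is constant on a general
fibre of $\Ct Y \to Y$, since otherwise $X$ would be covered by rational curves.
So $\phi$ lies over a rational map $f : Y \dashrightarrow X$. This map is
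birational, because $\dim X = \dim Y$ and $\C(X)$ is algebraically closed in
$\C(\Ct X)$.

Let $W$ be any smooth projective variety with birational morphisms
$\alpha : W \to X$ and $\beta : W \to Y$ such that $\alpha = f \circ \beta$.
Then $\phi$ induces a birational map over $W$ between the total spaces of
$\beta^* \Omega_Y$ and $\alpha^* \Omega_X$. The closure of its graph is affine
over each of these total spaces. It is also proper over each, being closed in
$W \times_{Y \times X} \Gamma$. A finite birational morphism onto a normal
variety is an isomorphism, so the two total spaces are isomorphic over $W$.
Restricting their relative tangent bundles to a section, we get
\begin{equation} \label{eqn:bundles}
\alpha^* \Omega_X \cong \beta^* \Omega_Y .
\end{equation}

Now choose $W$ so that $\beta$ is a composition of blow-ups with smooth centres.
The fibres of $\beta$ are then connected by chains of rational curves. Let
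$\nu : \PP^1 \to W$ be a curve in such a fibre. By (\ref{eqn:bundles}) the
bundle $(\alpha \nu)^* \Tan_X$ is trivial, so the derivative
$\OO(2) \to (\alpha \nu)^* \Tan_X$ is zero and $\alpha \nu$ is constant. Thus
$\alpha$ contracts the fibres of $\beta$, and $f$ is a morphism. The same
argument applies to $f^{-1}$.
\end{proof}

Recall that the bundle $\Tan_X$ is {\em big} if
$\mrm{H}^0(X, \opn{Sym}^j \Tan_X \otimes \OO(-H)) \neq 0$ for some $j$ and some
ample divisor $H$. We come to the main theorem.

\begin{thm} \label{thm:main}
Let $X$ and $Y$ be smooth projective complex varieties, with $n := \dim X$, such
that $\DD_X$ and $\DD_Y$ are derived Morita equivalent. Assume one of the
following:
\begin{enumerate}
\item[(a)] $X$ is of general type.
\item[(b)] $X$ is not uniruled, and some Chern number of $X$ is nonzero.
\item[(c)] $X$ has Picard number one, $s_n(X) \neq 0$, and $\Tan_X$ is not big.
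\end{enumerate}
Then $X \cong Y$.
\end{thm}

\begin{proof}
In each case Theorem \ref{thm:bir} provides a map $\phi$ as above. Cases (a) and
(b) follow from Lemma \ref{lem:iso}.

Consider case (c). By Lemma \ref{lem:crep}, $\phi$ induces an isomorphism
\[ \opn{Pic} X = \opn{Pic} \Ct X \cong \opn{Pic} \Ct Y = \opn{Pic} Y . \]
It respects the subgroups $\opn{Pic}^0$, these being the maximal divisible
subgroups. So $Y$ has Picard number one. Let $H$ be ample on $X$, and let $H'$
be the corresponding class on $Y$; then $H'$ or $-H'$ is ample. If $-H'$ were
ample, a positive multiple of $-H$ would have a nonzero section on $\Ct X$, and
$\Tan_X$ would be big. Therefore $H'$ is ample.

The class $a^* H - b^* H'$ is represented by a divisor $E$ that is exceptional
for both $a$ and $b$. Moreover $E$ is $b$-nef and $-E$ is $a$-nef. The
negativity lemma gives $E = 0$. Now $H$ and $H'$ have positive degree on all
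complete curves in the respective cotangent bundles. So $a$ and $b$ contract the
same curves, and $\phi$ is an isomorphism.

Let $f : Y \to X$ be the composition of the zero section, $\phi$ and the
projection. It is finite, since $\phi(Y)$ is a complete subvariety of $\Ct X$.
It is also a homotopy equivalence, so it has degree one. Hence $f$ is an
isomorphism.
\end{proof}

\begin{cor}
Let $X$ be a projective K3 surface, a projective hyperk\"ahler manifold, a
projective Calabi--Yau manifold with nonzero Euler number, or a smooth
hypersurface of degree $d \geq 3$ in $\PP^{n+1}$ with $n \geq 3$. Then
$\Db(\DD_X)$ determines $X$ among smooth projective varieties.
\end{cor}

\begin{proof}
Case (b) applies to the first three classes; for the first two note that
$\chi(\OO_X) \neq 0$. A hypersurface as in the statement has Picard number one,
and its tangent bundle is not even pseudo-effective \cite{HLS}. Its top Segre
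number is
\[ (-1)^n \, d \left( \binom{2n+1}{n} - d \binom{2n}{n-1} \right) , \]
which vanishes only if $dn = 2n + 1$. So case (c) applies.
\end{proof}

\begin{cor} \label{cor:stable}
Let $X$ and $Y$ be smooth projective complex varieties such that $\DD_X$ and
$\DD_Y$ are derived Morita equivalent. If $s_n(X) \neq 0$, where
$n := \dim X$, then $X \times \PP^n$ and $Y \times \PP^n$ are birational.
Moreover $X$ and $Y$ have the same Hodge numbers.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:bir}. By Lemma \ref{lem:crep}
and the change of variables formula of motivic integration \cite{DL}, the
varieties $\Ct X$ and $\Ct Y$ have the same Hodge--Deligne polynomial. Dividing
by the polynomial of $\mathbb{A}^n$ gives the second assertion.
\end{proof}

\section{Counterexamples}

In this section we show that both conditions in Theorem \ref{thm:main}(b) are
needed. The first example is a relative Radon transform. Over a point this
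equivalence is well known (see \cite{Ma}), and the relative version is no
harder.

\begin{prop} \label{prop:radon}
Let $E$ be a vector bundle of rank $r \geq 2$ on a smooth projective complex
variety $S$. Put $X := \PP(E)$ and $Y := \PP(E^\vee)$. Then $\DD_X$ and $\DD_Y$
are derived Morita equivalent.

If $E = \OO \oplus \OO \oplus \OO(1)$ on $\PP^1$, then $X$ and $Y$ are
nonisomorphic rational threefolds with Euler number $6$.
\end{prop}

\begin{proof}
Let $j : N \to Y \times_S X$ be the complement of the incidence divisor. View
$j_! \C_N$ as a sheaf on $Y \times X$, and $\mrm{R} j_* \C_N$ as a complex on
$X \times Y$. Their convolution is supported on $X \times_S X$.

Let $x \neq x'$ lie over $s \in S$, and let $H_x, H_{x'} \subset Y_s$ be the
corresponding hyperplanes. The pair $(Y \times_S X, N)$ is locally trivial over
$X$, and the two hyperplanes are transverse. So the stalk of the convolution at
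$(x', x)$ computes the cohomology of the pair
$(Y_s \setminus H_{x'}, \, H_x \setminus H_{x'})$. Both members of the pair are
affine spaces, so the stalk is zero. On the diagonal the convolution is the
direct image with compact supports of $\C_N$ along the affine bundle $N \to X$,
namely $\C_X[2 - 2r]$.

The same computation works in the other order. By Verdier duality and the
Riemann--Hilbert correspondence we obtain regular holonomic kernels that are
inverse to each other up to a shift.

In the special case, one of the two threefolds is the blow-up of $\PP^3$ along a
line, which is Fano. The other contains a rational curve with normal bundle
$\OO(-1)^{2}$, so it is not Fano.
\end{proof}

The second example uses the Fourier transform of Laumon \cite{La} and Rothstein
\cite{Ro}. For an abelian variety $J$ with dual $\hat{J}$, let
$\rho : J^\natural \to \hat{J}$ be the moduli space of line bundles on $J$ with
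flat connection. The universal line bundle induces an equivalence
\[ \Db(\DD_J) \cong \Db(\opn{Coh} J^\natural) . \]
It is compatible with group automorphisms of $J$. It turns translation by
$c \in J$ into tensoring with $\rho^* \mathcal{P}_{\pm c}$, where
$\mathcal{P}_c \in \opn{Pic}^0 \hat{J}$ is the line bundle corresponding to $c$.
These compatibilities are isomorphisms of kernels.

\begin{thm} \label{thm:pi1}
There are smooth projective complex fourfolds $X$ and $Y$ with nef canonical
classes, such that $\DD_X$ and $\DD_Y$ are derived Morita equivalent, but the
groups $\pi_1(X)$ and $\pi_1(Y)$ are not isomorphic.
\end{thm}

\begin{proof}
Let $C$ be the genus two curve $y^2 = x^5 - x$, and let $G := \opn{Aut} C$. This
group acts on $J := \opn{Pic}^0 C$ and on $J' := \opn{Pic}^1 C$.

We first check that $G$ has no fixed point on $J'$. A point fixed by the
hyperelliptic involution is a theta characteristic. Such a class corresponds
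either to one of the six Weierstrass points, or to a partition of them into two
triples. The group $G$ permutes these points as the rotation group of an
octahedron permutes its vertices. That group, and its only subgroup of index
two, are transitive on the vertices. So neither a point nor a partition is
fixed.

Next we construct an equivalence that intertwines the two actions. Choose a
theta characteristic $\vartheta$, and use it to identify $J'$ with $J$. An
element $g \in G$ then acts on $J'$ by
\[ g'(z) = g(z) + c(g), \qquad c(g) := g \vartheta - \vartheta \in J[2] . \]
The divisor $\Theta := C - \vartheta \subset J$ satisfies
$g \Theta = \Theta + c(g)$. Transport $\OO(\Theta)$ to a line bundle $L$ on
$\hat{J}$ by the principal polarization, which is $G$-equivariant. Then
$g_* L \cong L \otimes \mathcal{P}_{c(g)}$; signs do not matter, as $c(g)$ has
order at most two. Let $\Phi : \Db(\DD_J) \to \Db(\DD_{J'})$ be the equivalence
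that corresponds to tensoring with $\rho^* L$. The compatibilities recalled
above give isomorphisms of DG functors
\[ \Phi \circ g_* \cong g'_* \circ \Phi . \]

Thus the two-sided tilting complex $T$ of $\Phi$ is invariant, up to
isomorphism, under the diagonal action of $G$ on $J' \times J$. It has the same
self-extensions as the diagonal bimodule: none in negative degrees, and $\C$ in
degree zero. So the only obstruction to making $T$ equivariant is a class in
$\mrm{H}^2(G, \C^\times)$. This class vanishes on a Schur cover $\tilde{G}$ of
$G$, which is a finite group. Hence $\Phi$ can be made a
$\tilde{G}$-equivariant DG equivalence.

By the Godeaux--Serre construction \cite{Se}, $\tilde{G}$ acts freely on a
smooth complete intersection surface $F$. This surface is simply connected, and
we may take its degree so high that $K_F$ is ample. Put
\[ X := (J \times F) / \tilde{G}, \qquad Y := (J' \times F) / \tilde{G} . \]
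These are smooth projective fourfolds with nef canonical classes. By \'etale
descent, their DG categories of $\DD$-modules are the categories of
$\tilde{G}$-equivariant objects on $J \times F$ and on $J' \times F$. So the
equivariant equivalence $\Phi \otimes \mrm{id}$ induces an equivalence
$\Db(\DD_X) \cong \Db(\DD_Y)$.

Both fundamental groups are extensions of $\tilde{G}$ by $\Z^4$. The first
extension splits, because $\tilde{G}$ fixes $0 \in J$. So $\pi_1(X)$ has a
subgroup of order $|\tilde{G}|$. A subgroup of $\pi_1(Y)$ of that order would
map isomorphically onto $\tilde{G}$. It would act by affine transformations on
the universal cover $\C^2$ of $J'$, and would fix the barycentre of an orbit.
Then $G$ would have a fixed point on $J'$, which we have excluded.
\end{proof}

\begin{rem}
The fourfolds in Theorem \ref{thm:pi1} are not stably birational, so Corollary
\ref{cor:stable} also fails without a numerical hypothesis. The torsor
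$\opn{Pic}^1 C$ measures the failure of the principal polarization to come from
an invariant line bundle. Its arithmetic analogue is the class studied by Poonen
and Stoll \cite{PS}.
\end{rem}

\begin{rem}
Our results leave open the varieties that are not uniruled, are not of general
type, and have only zero Chern numbers. Calabi--Yau threefolds with Euler number
zero are examples. Theorem \ref{thm:pi1} suggests that such a variety is
determined by $\Db(\DD_X)$ unless some finite \'etale cover of it is a smooth
family of abelian varieties. We have not proved this, and we have no
classification of the equivalences between uniruled varieties.
\end{rem}

\end{document}
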